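\documentclass{llncs}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{times}

\newcommand{\ceil}[1]{\lceil{#1}\rceil}
\newcommand{\floor}[1]{\lfloor{#1}\rfloor}
\newcommand{\Zq}{\mathbb{Z}_q}
\newcommand{\tO}{\tilde{O}}

\begin{document}

\title{Fast Approximate Text-to-Pattern Distances}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We give a faster method for approximating the distance between a pattern of length $m$ and every window of a text of length $n$. For the Hamming distance, our algorithm achieves relative error $\epsilon$ in time $\tO(n/\epsilon^{2/3})$. The best previous bound we know of is $\tO(n/\epsilon^{0.93})$, and it requires fast matrix multiplication, which we do not use. We obtain the same running time for the $\ell_p$ distance for every fixed $p>0$, where the previous bound was $\tO(n/\epsilon)$, even for $\ell_1$. The method counts matches modulo a random prime, and cancels the resulting false matches using pseudo-random hashes whose small values can be located quickly. A new decomposition of the two strings then turns additive error into relative error. We also show that any exponent below $2/3$ would approximate an $N\times N$ matrix product beyond the accuracy $\sqrt N$ of sampling, in truly subcubic time.
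\end{abstract}

\section{Introduction}
\label{sec:intro}

Comparing a pattern with every window of a text is a basic task in string processing. For a pattern of length $m$ and a text of length $n$, all the Hamming distances can be found with one convolution per symbol~\cite{fp}, or in time $\tO(n\sqrt m)$ over any alphabet~\cite{abrahamson}. Much faster algorithms exist when a relative error $\epsilon$ is allowed. Their running times are nearly linear in $n$, so the remaining question is the price of accuracy. In this paper we reduce this price to $\epsilon^{-2/3}$.

Karloff~\cite{karloff} gave an $\tO(n/\epsilon^2)$ algorithm, which Kopelowitz and Porat~\cite{kp15,kp18} improved to $\tO(n/\epsilon)$. The bound $\tO(n/\epsilon)$ was extended to the $\ell_1$ distance by Gawrychowski and Uzna\'nski~\cite{gu}, and to all $\ell_p$ distances by Studen\'y and Uzna\'nski~\cite{su}. For the Hamming distance, time $\tO(n)$ is possible for very long patterns, $m\ge\epsilon^{-28}$~\cite{cgkkp}, and time $n^{1+o(1)}/\epsilon$ is possible deterministically~\cite{fjx}. The closest work to ours is by Chan, Jin, Vassilevska Williams and Xu~\cite{cjvx}, who used fast matrix multiplication to approximate Hamming distances in time $\tO(n/\epsilon^{0.93})$ for all $m$. Their work leaves open how far the exponent can be lowered, and whether an exponent below $1$ is possible for general $\ell_p$ distances.

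Our main result is a randomized algorithm with running time $\tO(n/\epsilon^{2/3})$, for the Hamming distance (Theorem~\ref{thm:hamming}) and for \emph{every} fixed $\ell_p$ distance (Theorem~\ref{thm:lp}). Its only algebraic tool is the fast Fourier transform (FFT). This settles the second question and gives a polynomial improvement on the first. We do not prove that $2/3$ is optimal, but Theorem~\ref{thm:barrier} identifies an obstacle at exactly this exponent.

For sampling we use the fingerprinting technique of Bachrach and Porat~\cite{bp}. They fill a large implicit matrix with hashes of the form $f(x)+u\cdot g(x)$, and visit only the entries below a threshold. These entries are easy to find, since each column is an arithmetic progression, and they are independent enough for a variance bound. We apply this to the matrix of \emph{matching pairs} of positions, and use the sample to estimate the \emph{error} of another algorithm.

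To see the gain, suppose that $n=2m$, that there are $\sigma$ equally frequent symbols, and that we may spend time $Z$. We can then afford a convolution of length $Z/\sigma$ per symbol, which counts the matches with the shifts reduced modulo a random prime. Each shift receives about $m^2/Z$ false matches from other shifts, so an error of $\epsilon m$ requires $Z=m/\epsilon$. However, a single sample of $Z$ matching pairs estimates the number of false matches of every shift, with a standard deviation of only $m^2/(Z\sqrt\sigma)$. After subtracting this estimate, $Z=m/(\epsilon\sqrt\sigma)$ suffices. Exact counting takes time $m\sigma$, and the smaller of the two bounds is at most $m/\epsilon^{2/3}$.

An error of $\epsilon m$ is too large for shifts whose distance $k$ is much smaller than $m$. Our second contribution is a decomposition for such shifts. We remove $\tO(k)$ positions from each string, so that all the matches involving any other position can be counted \emph{exactly} in nearly linear time. Only the removed positions contribute to the error.

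Several of our ingredients are known. Separating frequent from rare symbols goes back to~\cite{abrahamson}. Hashing positions before an FFT is used in~\cite{ch,pagh}, and for approximate match counts in~\cite{fjx}. A different correction for the noise of an estimator appears in~\cite{kp15}. Our decomposition combines the fact that nearby approximate occurrences yield approximate periods~\cite{cfpss} with ball growing~\cite{awerbuch}. For $\ell_p$ we use separated intervals and Taylor expansions, as in the fast multipole method~\cite{gr}.

\subsection{Preliminaries}
\label{sec:prelim}

We write $[M]=\{0,\ldots,M-1\}$, and logarithms are to base $2$. The pattern $P$ is indexed by $[m]$ and the text $T$ by $[n]$. Their symbols are integers in $[U]$, where $U=n^{O(1)}$. We work on a word RAM, and $\tO$ hides factors polylogarithmic in $n/\epsilon$, where $0<\epsilon\le\frac12$. An event holds \emph{with high probability} (w.h.p.) if its failure probability can be made at most $n^{-C}$ for any constant $C$.

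Fix a rational constant $p\ge0$. Let $\delta(a,a')=|a-a'|^p$ for $a\ne a'$, and let $\delta(a,a)=0$. Any sequence $a_0,\ldots,a_u$ with $u\ge1$ has a step of length at least $|a_0-a_u|/u$, so
\begin{equation}
\label{eq:triangle}
\delta(a_0,a_u)\le u^p\sum_{v=1}^u\delta(a_{v-1},a_v).
\end{equation}

\begin{definition}
The \emph{distance at shift} $s\in[n-m+1]$ is $d(s)=\sum_{j\in[m]}\delta(P[j],T[j+s])$. An \emph{$\epsilon$-approximation} is a list of values $\hat d(s)$ such that $|\hat d(s)-d(s)|\le\epsilon\, d(s)$ for all $s$.
\end{definition}

For $p=0$ this is the Hamming distance. For $p>0$ it is the $p$'th power of the $\ell_p$ distance, and taking the root changes $\epsilon$ only by a constant factor. We use earlier algorithms only at constant accuracy.

\begin{theorem}[Rough Estimates~\cite{karloff,su}]
\label{thm:rough}
For every fixed $p\ge0$, a $\frac13$-approximation can be computed w.h.p.\ in time $\tO(n)$.
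\end{theorem}

\begin{definition}
An \emph{instance} of length $M\le n$ consists of sets $A,B\subseteq[M]$, integer labels $\lambda(j)$ for $j\in A$ and $\mu(i)$ for $i\in B$, and weights
$w(j,i)=\sum_{\nu=1}^R\alpha_\nu(j)\beta_\nu(i)$.
Here $R=\tO(1)$, and the $\alpha_\nu(j),\beta_\nu(i)$ are given dyadic rationals. All labels and numbers have $\tO(1)$ bits. A pair $(j,i)\in A\times B$ is a \emph{match} if $\lambda(j)=\mu(i)$, and its \emph{shift} is $i-j$. For $|s|<M$, the \emph{match sum} $c(s)$ is the total weight of the matches of shift $s$.
\end{definition}

We denote by $K=|A|+|B|\le 2M$ the \emph{size} of the instance, and by $W$ an upper bound on $|w(j,i)|$ over all matches. For the Hamming distance one may take $w\equiv1$ throughout.

\section{Pseudo-Random Sampling of Matches}
\label{sec:hashes}

We arrange the matches of an instance in columns, one for each $j\in A$. If $i_0<i_1<\cdots$ are the positions of $B$ with label $\lambda(j)$, then row $u$ of column $j$ is the match $(j,i_u)$. Once $B$ is sorted by label, we can access any entry without writing the matrix down.

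Let $q$ be a prime with $M<q\le2M$, and let $f,g$ be independent uniformly random polynomials of degree at most $1$ over $\Zq$. Following~\cite{bp}, we give row $u$ of column $j$ the hash
$$h_u(j)=(f(j)+u\cdot g(j))\bmod q .$$
Given an integer threshold $1\le t\le q$, a match is \emph{sampled} if its hash is smaller than $t$. We denote $\pi=t/q$.

\begin{lemma}[Independent Pairs]
\label{lem:pairwise}
Every match is sampled with probability $\pi$, and these events are pairwise independent.
\end{lemma}
\begin{proof}
Row and column indices are smaller than $q$. For $j\ne j'$, the four values $f(j)$, $g(j)$, $f(j')$, $g(j')$ are independent and uniform, so any hash in column $j$ and any hash in column $j'$ are independent and uniform. For $u\ne u'$, the map $(f(j),g(j))\mapsto(h_u(j),h_{u'}(j))$ is a bijection of $\Zq^2$, so the same holds within a column.
\qed
\end{proof}

The next lemma is the column procedure of~\cite{bp}, which builds on~\cite{pt}. The appendix has a short proof of the form we need.

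\begin{lemma}[Listing a Column]
\label{lem:column}
Given $a,b\in\Zq$ and $y,t\le q$, the set $I=\{u\in[y]:(a+ub)\bmod q<t\}$ can be counted in time $\tO(1)$ and listed in time $\tO(1+|I|)$.
\end{lemma}

Thus we can find the size of the sample in time $\tO(K)$, and list it in additional time $\tO(1)$ per sampled match. These two lemmas are all that we use about the sample. A fully independent sample would have the same variance, while this one is determined by four random residues.

\section{Estimating Match Sums Using the Sample}
\label{sec:additive}

We first describe the count that the sample will correct. For a modulus $r$, the \emph{folded sum} $C_r(s)$ is the total weight of the matches whose shift is congruent to $s$ modulo $r$.

\begin{lemma}[Folded Sums]
\label{lem:fold}
For an instance with $\sigma\ge1$ distinct labels, all the folded sums modulo $r$ can be computed exactly in time $\tO(K+\sigma r)$. In particular, all the match sums can be computed exactly in time $\tO(\sigma M)$.
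\end{lemma}
\begin{proof}
For each label and each $\nu\le R$, form the polynomials $\sum_j\alpha_\nu(j)X^{-j}$ and $\sum_i\beta_\nu(i)X^{i}$ modulo $X^r-1$, summing over the positions with that label, and multiply them by FFT. In the sum of all these products, the coefficient of $X^{s\bmod r}$ is $C_r(s)$. For $r=2M$ we have $C_r(s)=c(s)$.
\qed
\end{proof}

The \emph{frequency} of a label is its number of occurrences in $A$ and $B$ together. For now, suppose that the instance has size at most $K$ and that all its frequencies lie in $[F,2F)$, where $1\le F\le K\le 2M$. Then there are at most $K/F$ labels. A label of frequency $F'$ has at most $F'^2/4\le F'F$ matches, so there are at most $KF$ matches in total. Given an accuracy $0<\eta\le1$ with $\log\frac1\eta=\tO(1)$, we set
$$Z=\left\lceil\frac{\sqrt{KF}}{\eta}\right\rceil,\qquad
Q=\left\lceil\frac{8ZF\ceil{\log 2M}}{K}\right\rceil,\qquad
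t=\min\left\{q,\left\lceil\frac{qZ}{KF}\right\rceil\right\}.$$

\noindent $\textit{fold-and-correct}(A,B,\eta)$:
\begin{enumerate}
\item Choose $r$ uniformly among the first $Q$ primes, and compute the folded sums $C_r$.
\item Independently choose $f,g$. If more than $8\pi KF$ matches are sampled, abort and return zeros. Otherwise list the sample.
\item Let $Y(s)$ be the total weight of the sampled matches of shift $s$. Let $Y_r(s)$ be the total weight of those whose shift is congruent to $s$ modulo $r$.
\item For each $|s|<M$, return $\hat c(s)=C_r(s)-\frac1\pi\bigl(Y_r(s)-Y(s)\bigr)$.
\end{enumerate}

The sampled matches of shift $s$ cancel in step 4. The variance of $\hat c(s)$ therefore does not grow with the number of true matches at $s$.

\begin{theorem}[Corrected Estimator]
\label{thm:corrected}
The procedure runs in time $\tO(M+\sqrt{KF}/\eta)$. For each $s$, with probability at least $\frac34$ it returns a value within $\eta KW$ of $c(s)$.
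\end{theorem}
\begin{proof}
The first $Q$ primes have magnitude $\tO(Q)$ and are found by a sieve. By Lemma~\ref{lem:fold}, step 1 takes time $\tO(K+QK/F)=\tO(K+Z)$. We have $\pi KF\le Z+KF/q\le Z+2K$, so by Lemma~\ref{lem:column} step 2 takes time $\tO(M+Z)$. Steps 3 and 4 make one pass over the sample and one over the shifts.

The expected size of the sample is at most $\pi KF$, so we abort with probability at most $\frac18$. It remains to show that the formula for $\hat c(s)$, evaluated without aborting, errs by more than $\eta KW$ with probability at most $\frac18$.

Let $\mathcal X$ be the set of matches whose shift is congruent to $s$ modulo $r$ but different from $s$. Let $\xi_{j,i}$ indicate that $(j,i)$ is sampled. Then
$$\hat c(s)-c(s)=\sum_{(j,i)\in\mathcal X}w(j,i)\left(1-\frac{\xi_{j,i}}{\pi}\right).$$
This is zero if $\pi=1$, so assume that $\pi<1$, in which case $\pi\ge Z/(KF)$. Given $r$, Lemma~\ref{lem:pairwise} shows that the summands have mean zero and are uncorrelated. Hence the conditional second moment is at most $W^2|\mathcal X|/\pi$. A match of shift $s'\ne s$ belongs to $\mathcal X$ only if $r$ divides $s'-s$. As $0<|s'-s|<2M$, at most $\log 2M$ primes do so. Therefore $E|\mathcal X|\le KF\log(2M)/Q\le K^2/(8Z)$, and
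$$E\bigl[(\hat c(s)-c(s))^2\bigr]\le W^2\cdot\frac{K^2}{8Z}\cdot\frac{KF}{Z}\le\frac{(\eta KW)^2}{8}.$$
Markov's inequality completes the proof.
\qed
\end{proof}

\paragraph{Handling All Shifts and All Frequencies}
We run the procedure independently an odd number $J$ of times, and take the median for each shift. The median is inaccurate only if at least half of the runs are. By Hoeffding's inequality~\cite{hoeffding}, this has probability at most $e^{-J/8}$. Thus with $J=O(\log n)$ all the shifts are accurate w.h.p. We can now drop the assumption on the frequencies.

\begin{theorem}[Additive Estimator]
\label{thm:additive}
For any instance, all the match sums can be estimated within $\eta KW$, w.h.p., in time $\tO(M+M^{1/3}(K/\eta)^{2/3})$.
\end{theorem}
\begin{proof}
Group the labels by frequency into ranges $[F,2F)$, where $F$ is a power of two. There are at most $\log 4M$ groups, and $c(s)$ is the sum of their match sums. A group can be solved exactly in time $\tO(MK/F)$ by Lemma~\ref{lem:fold}. It can also be estimated within $\eta KW/\log 4M$ in time $\tO(M+\sqrt{KF}/\eta)$ by the median estimator. We use the cheaper option, and
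$$\min\left\{\frac{MK}{F},\frac{\sqrt{KF}}{\eta}\right\}
\le\left(\frac{MK}{F}\right)^{1/3}\left(\frac{\sqrt{KF}}{\eta}\right)^{2/3}
=M^{1/3}\left(\frac K\eta\right)^{2/3}.$$
Summing the times and the errors over the groups gives the claim.
\qed
\end{proof}

\section{Fast Method for Achieving Relative Error}
\label{sec:relative}

The error in Theorem~\ref{thm:additive} is proportional to the size of the instance. We now shrink the instance until its size is comparable to the distance being estimated.

Multiplying the estimates of Theorem~\ref{thm:rough} by $\frac32$ gives values $\tilde d(s)\in[d(s),2d(s)]$. We condition on their correctness. If $\tilde d(s)=0$ we output $0$. Otherwise, the \emph{scale} of $s$ is the least power of two $k\ge\tilde d(s)$, so that
\begin{equation}
\label{eq:scale}
d(s)\le k<4d(s).
\end{equation}
There are $O(\log n)$ scales. Let $\tau=\ceil{\log(m+1)}$, and cut the range of shifts into intervals of at most $\floor{m/(2\tau)}+1$ consecutive values, using at most $1+2\tau n/m$ intervals. A \emph{block} is a nonempty set $H$ consisting of the shifts of one scale in one interval. There are $\tO(n/m)$ blocks, and we handle each separately.

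Fix a block $H$ of scale $k$. We translate the text so that $\min H=0$, denote $z=\max H\le m/(2\tau)$, and discard the text outside $[M]$, where $M=m+z$. From now on $T$ denotes this substring. Let
$$D=H-H=\{s-s':s,s'\in H\},\qquad \Gamma=12\cdot6^p\tau^{p+1}=\tO(1).$$
The set $D$ is symmetric and contains both $H$ and $-H$. Given an integer \emph{width} $b\ge1$, the \emph{cell} of a symbol $a$ is $\floor{a/b}$. For the Hamming distance we only need $b=1$, where cells and symbols coincide. The following decomposition is constructed in Section~\ref{sec:regular}.

\begin{lemma}[Regular Positions]
\label{lem:regular}
Let $S$ be either $P$ or $T$, and let $b$ be a width. In time $\tO(m)$ we can mark each position of $S$ as regular or irregular, and compute a list $\Lambda_S(y)$ of $O(\log n)$ cells for each $y\in[M]$, so that w.h.p.:
\begin{enumerate}
\item At most $4\Gamma k/b^p$ positions are irregular.
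\item For every $y\in[M]$ and every regular position $x\in y+D$, the cell of $S[x]$ is in $\Lambda_S(y)$.
\end{enumerate}
\end{lemma}

As the shift ranges over $H$, each position therefore meets only a few different cells at regular positions of the other string. This is as useful as having a small alphabet.

\begin{lemma}[Short Lists]
\label{lem:lists}
Consider an instance of length $M$. Suppose that each $j\in A$ has a given list of at most $L=\tO(1)$ labels, which contains $\mu(i)$ for all $i\in B\cap(j+H)$. Then w.h.p.\ we can compute $c(s)$ exactly for all $s\in H$ in time $\tO(M)$. The same holds if each $i\in B$ has such a list containing $\lambda(j)$ for all $j\in A\cap(i-H)$.
\end{lemma}
\begin{proof}
We work in rounds. In each round, every label occurring in the instance or in a list receives an independent random color from $[2L]$. A position $j\in A$ is \emph{isolated} if no label in its list, other than $\lambda(j)$, has the color of $\lambda(j)$. This has probability at least $\frac12$. If $j$ is isolated, $s\in H$ and $j+s\in B$, then $\lambda(j)$ and $\mu(j+s)$ have the same color exactly when they are equal.

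Apply Lemma~\ref{lem:fold} to the isolated positions and to $B$, with colors in place of labels. In time $\tO(LM)$, this gives the exact contribution of the isolated positions to $c(s)$ for all $s\in H$. We then delete these positions from $A$. After $O(\log n)$ rounds, $A$ is empty w.h.p. The second statement is symmetric.
\qed
\end{proof}

A \emph{cell instance} of width $b$ and integer offset $o$ is an instance with $A\subseteq[m]$, $B=[M]$, and labels
$$\lambda(j)=\floor{P[j]/b}+o,\qquad \mu(i)=\floor{T[i]/b}.$$
We estimate its match sums as follows.

\medskip
\noindent $\textit{block-estimate}(H,A,b,o,w,\eta)$:
\begin{enumerate}
\item Apply Lemma~\ref{lem:regular} to $P$ and to $T$. Split $A$ into $A_{\rm reg},A_{\rm irr}$ and $B$ into $B_{\rm reg},B_{\rm irr}$.
\item Solve $(A,B_{\rm reg})$ by Lemma~\ref{lem:lists}, with the lists $\Lambda_T(j)$.
\item Solve $(A_{\rm reg},B_{\rm irr})$ by Lemma~\ref{lem:lists}, with the lists $\Lambda_P(i)+o$.
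\item Estimate $(A_{\rm irr},B_{\rm irr})$ by Theorem~\ref{thm:additive}, with accuracy $\eta$.
\item For each $s\in H$, return the sum of the three results.
\end{enumerate}

\begin{theorem}[Block Estimator]
\label{thm:block}
The procedure runs in time $\tO(m/\eta^{2/3})$. W.h.p., it estimates $c(s)$ within $8\eta\Gamma kW/b^p$ for all $s\in H$.
\end{theorem}
\begin{proof}
The three subinstances partition $A\times B$. Since $j+H\subseteq j+D$ and $i-H\subseteq i+D$, the lists in steps 2 and 3 satisfy the hypothesis of Lemma~\ref{lem:lists}. Hence these steps are exact, and steps 1--3 take time $\tO(m)$. The instance in step 4 has size $K\le8\Gamma k/b^p$, which gives the error bound. It also has $K\le 2M\le3m$, which gives the time bound.
\qed
\end{proof}

\begin{theorem}[Hamming Distances]
\label{thm:hamming}
For $p=0$, an $\epsilon$-approximation can be computed w.h.p.\ in time $\tO(n/\epsilon^{2/3})$.
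\end{theorem}
\begin{proof}
In each block take $A=[m]$, $b=1$, $o=0$ and $w\equiv1$, so that $d(s)=m-c(s)$. Apply Theorem~\ref{thm:block} with $\eta=\epsilon/(32\Gamma)$. The error is at most $\epsilon k/4$, which is at most $\epsilon\,d(s)$ by~(\ref{eq:scale}). There are $\tO(n/m)$ blocks, each taking time $\tO(m/\epsilon^{2/3})$, and w.h.p.\ they all succeed.
\qed
\end{proof}

For $p>0$ we classify the pairs of symbols by the magnitude of their difference. Within a class, the cost of a pair is almost a polynomial in this difference. The following standard fact is proved in the appendix.

\begin{lemma}[Polynomial Weights]
\label{lem:poly}
For fixed $p>0$ we can compute, in time $\tO(1)$, a polynomial $\psi$ of degree $O(\log\frac1\epsilon)$ with dyadic coefficients of $\tO(1)$ bits, such that $|\psi(y)-y^p|\le\epsilon/4$ for all $y\in[1,4]$.
\end{lemma}

\begin{theorem}[$\ell_p$ Distances]
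\label{thm:lp}
For every fixed $p>0$, an $\epsilon$-approximation can be computed w.h.p.\ in time $\tO(n/\epsilon^{2/3})$.
\end{theorem}
\begin{proof}
Fix a block. For a pair of positions $(j,i)$ and a level $\ell\ge0$, denote
$$\Delta_\ell=\floor{T[i]/2^\ell}-\floor{P[j]/2^\ell}.$$
The sequence $|\Delta_\ell|$ is nonincreasing, and it vanishes once $2^\ell\ge U$. Also, $|\Delta_{\ell+1}|\le1$ implies $|\Delta_\ell|\le3$.

We use the classes $(\ell,o)$ with $0\le\ell\le\ceil{\log U}$ and $o\in\{\pm2,\pm3\}$, and the two classes $(0,\pm1)$. Let $G=O(\log n)$ be their number. A pair belongs to the class $(\ell,o)$ if $\Delta_\ell=o$ and $|\Delta_{\ell+1}|\le1$. A pair with $\Delta_0=0$ belongs to no class. A pair with $|\Delta_0|=1$ belongs only to $(0,\Delta_0)$. Any other pair belongs only to $(\ell,\Delta_\ell)$, for the last $\ell$ with $|\Delta_\ell|\ge2$.

Each class is the set of matches of a cell instance with width $b=2^\ell$ and offset $o$. Indeed, $\Delta_\ell=o$ says that the labels agree. Given this, $\Delta_{\ell+1}=\floor{(v+o)/2}-\floor{v/2}$ for $v=\floor{P[j]/b}$. This value depends only on $j$, and we let $A$ be the set of $j$ for which it lies in $\{-1,0,1\}$.

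For a match of this instance, $T[i]-P[j]$ has the sign of $o$, and $b\le|T[i]-P[j]|\le4b$. We use the weights
$$w(j,i)=\psi\bigl(\mathrm{sign}(o)\cdot(T[i]-P[j])/b\bigr).$$
Expanding in powers of $P[j]$ puts them in the required form, with $R=1+\deg\psi$. The weight of a match is positive and at most $W=4^p+1$, and $b^pw(j,i)=(1\pm\frac\epsilon4)\,\delta(P[j],T[i])$. Writing $c_{\ell,o}$ for the match sums of the class, we get
$$\sum_{(\ell,o)}2^{\ell p}\,c_{\ell,o}(s)=\left(1\pm\frac\epsilon4\right)d(s).$$

Apply Theorem~\ref{thm:block} to each class with $\eta=\epsilon/(128\,\Gamma WG)$. The factor $2^{\ell p}$ cancels the factor $b^{-p}$ in the error bound, so the total error in the sum is at most $G\cdot8\eta\Gamma kW=\epsilon k/16\le\epsilon\,d(s)/4$. The absolute values of the estimated summands add up to at most $2d(s)$. Hence evaluating the factors $2^{\ell p}$ with relative error $\epsilon/8$ adds at most another $\epsilon\,d(s)/4$. Since $1/\eta=\tO(1/\epsilon)$, each of the $\tO(n/m)$ blocks takes time $\tO(m/\epsilon^{2/3})$.
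\qed
\end{proof}

\subsection{Finding the Regular Positions}
\label{sec:regular}

We prove Lemma~\ref{lem:regular}. The elements of $D$ are approximate periods of both strings, and so are their short sums. We look for a set of such sums which hardly grows when $D$ is added once more. Let $E_0=\{0\}$ and $E_{u+1}=E_u+D$. All these sets are symmetric, and for $u\le\tau$ we have $E_u\subseteq[-uz,uz]\subseteq[-m/2,m/2]$.

\begin{lemma}[Slow Growth]
\label{lem:growth}
There is a $\theta<\tau$ with $|E_{\theta+1}|\le2|E_\theta|$. It can be found, along with both sets, in time $\tO(m)$.
\end{lemma}
\begin{proof}
Otherwise $|E_\tau|>2^\tau\ge m+1$, whereas $[-m/2,m/2]$ contains at most $m+1$ integers. The set $D$ and each successive $E_u$ are computed with one FFT.
\qed
\end{proof}

For a string $S$, let $\rho_S(e)=\sum_x\delta(S[x],S[x+e])$, where the sum is over all $x$ such that both $x$ and $x+e$ are positions of $S$.

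\begin{lemma}[Sums Are Approximate Periods]
\label{lem:periods}
For every $e\in E_\theta$ we have $\rho_P(e)\le\Gamma k$ and $\rho_T(e)\le\Gamma k$.
\end{lemma}
\begin{proof}
First let $e=s-s'$ with $s,s'\in H$. Apply~(\ref{eq:triangle}) to the sequence $P[x]$, $T[x+s]$, $P[x+e]$. Its first step is a term of $d(s)$ and its second step is a term of $d(s')$. Summing over $x$ gives $\rho_P(e)\le2^{p+1}k$.

Now let $e=e_1+\cdots+e_\theta$ with all $e_u\in D$, where we may assume that $\theta\ge1$. Let $x,x+e\in[m]$. We walk from $x$ to $x+e$ using these steps, in one of two fixed orders. If $x<m/2$ we take the nonnegative steps first. The walk then rises to at most $x+\theta z<m$ and descends to $x+e$. If $x\ge m/2$ we take the negative steps first. The walk then descends to at least $x-\theta z\ge0$ and rises to $x+e$. In both cases it stays in $[m]$. For a given order, distinct values of $x$ take the step $e_u$ from distinct positions. Thus~(\ref{eq:triangle}) gives
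$$\rho_P(e)\le2\theta^p\sum_{u=1}^\theta\rho_P(e_u)\le2^{p+2}\tau^{p+1}k\le\Gamma k .$$

Finally, let $x,x+e\in[M]$. If one of them is at least $m$, then the other is at least $m/2\ge z$. So both lie in $s+[m]$ for $s=0$ or for $s=z$, and these two shifts belong to $H$. Apply~(\ref{eq:triangle}) to the sequence $T[x]$, $P[x-s]$, $P[x+e-s]$, $T[x+e]$. Summing over $x$ and over the two shifts gives $\rho_T(e)\le2\cdot3^p(2k+\rho_P(e))$. By the bound $\rho_P(e)\le2^{p+2}\tau^{p+1}k$, this is at most $\Gamma k$.
\qed
\end{proof}

Call two symbols \emph{close} if they differ by less than $b$. The \emph{support} of a position $x$ of $S$ is the fraction of $e\in E_\theta$ for which $S[x+e]$ exists and is close to $S[x]$. In the following procedure, $J$ is a sufficiently large multiple of $\log n$.

\medskip
\noindent $\textit{find-regular}(S,H,b)$:
\begin{enumerate}
\item Compute $E_\theta$ and $E_{\theta+1}$.
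\item Estimate the support of each position using $J$ independent uniform elements of $E_\theta$. Mark the position as regular if the estimate is at least $\frac3{16}$, and as irregular otherwise.
\item For each $y\in[M]$, draw $J$ independent uniform elements $e$ of $E_{\theta+1}$. Whenever $S[y+e]$ exists, add its cell and the two adjacent cells to $\Lambda_S(y)$.
\end{enumerate}

\begin{proof}[of Lemma~\ref{lem:regular}]
The running time is $\tO(m)$, and each list has at most $3J$ cells. By Hoeffding's inequality, w.h.p.\ all the supports are estimated within $\frac1{16}$. Then regular positions have support at least $\frac18$, and irregular positions have support at most $\frac14$.

The string $S$ has length at least $m$, and every $e\in E_\theta$ has $|e|\le m/2$. So for every position $x$, at least one of $x+e$ and $x-e$ is a position. By symmetry, $S[x+e]$ exists for at least half of the $e\in E_\theta$. If $x$ is irregular, then for at least a quarter of the $e\in E_\theta$ this symbol exists and is not close to $S[x]$. Each such $e$ contributes at least $b^p$ to $\rho_S(e)$. By Lemma~\ref{lem:periods} the average of $\rho_S(e)$ over $E_\theta$ is at most $\Gamma k$, so there are at most $4\Gamma k/b^p$ irregular positions.

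Now let $x\in y+D$ be regular. Then $x+E_\theta\subseteq y+E_{\theta+1}$. Hence at least $|E_\theta|/8\ge|E_{\theta+1}|/16$ of the elements $e\in E_{\theta+1}$ have $S[y+e]$ close to $S[x]$. The cells of close symbols are equal or adjacent, so drawing any such $e$ puts the cell of $S[x]$ in $\Lambda_S(y)$. This fails with probability at most $(15/16)^J$. A union bound over the at most $M^2$ pairs $(x,y)$ completes the proof.
\qed
\end{proof}

\subsection{An Obstacle at the Exponent $2/3$}

Consider multiplying two $N\times N$ matrices with entries in $\{0,1\}$. Sampling $y$ of the inner indices takes time $N^2y$ and gives an error of about $N/\sqrt y$ per entry, so it requires cubic time to reach an error of $\sqrt N$. We know of no way to go polynomially below this error in truly subcubic time, other than through fast exact matrix multiplication. A better exponent in Theorem~\ref{thm:hamming} would achieve this. The proof, given in the appendix, uses the encoding of matrix products by strings that is attributed to Indyk (see~\cite{gu}).

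\begin{theorem}[Matrix Products]
\label{thm:barrier}
Suppose that Hamming distances can be $\epsilon$-approximated in time $\tO(n/\epsilon^\kappa)$ for some $0\le\kappa<\frac23$. Then for some $\gamma>0$, one call to this algorithm estimates all entries of the product of two $N\times N$ matrices over $\{0,1\}$ within $N^{1/2-\gamma}$, in time $O(N^{3-\gamma})$.
\end{theorem}

This is not a lower bound, since fast matrix multiplication does compute such products. It indicates that a further improvement needs more than a better sampling scheme.

\section{Conclusions}
\label{sec:conclusions}

We have shown that text-to-pattern distances can be approximated in time $\tO(n/\epsilon^{2/3})$, for the Hamming distance and for every fixed $\ell_p$ distance. A pairwise independent sample of the matches removes the bias of a folded convolution, and the decomposition into regular and irregular positions confines the remaining error to a set whose size is governed by the distance. Some questions are left for further work. Can fast matrix multiplication lower the exponent below $2/3$? Can the same bound be achieved deterministically? Does it hold for strings with wildcards, where inequality~(\ref{eq:triangle}) fails and our decomposition does not apply?

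\section{Appendix: Proofs}

Proof of Lemma~\ref{lem:column} (Listing a Column):
\begin{proof}
The indicator of $(a+ub)\bmod q<t$ equals $\floor{(a+ub)/q}-\floor{(a-t+ub)/q}$. Counting the elements of $I$ in an interval thus reduces to evaluating sums of the form
$$\Phi(y,a,b,q)=\sum_{u\in[y]}\floor{(a+ub)/q}.$$
Reducing $a$ and $b$ modulo $q$ changes $\Phi$ by an explicit arithmetic series, so assume that $0\le a,b<q$. If $b=0$ or $y=0$, the sum is zero. Otherwise let $y'=\floor{(a+(y-1)b)/q}<y$. For $1\le v\le y'$, exactly $y-\ceil{(vq-a)/b}$ indices $u\in[y]$ satisfy $a+ub\ge vq$. Summing over $v$ gives
$$\Phi(y,a,b,q)=yy'-\Phi(y',\,q-a+b-1,\,q,\,b).$$
The last two arguments follow Euclid's algorithm, so the recursion has depth $O(\log q)$. To list $I$, bisect $[y]$ recursively and discard the intervals whose count is zero. This visits $O(1+|I|\log q)$ intervals.
\qed
\end{proof}

\noindent Proof of Lemma~\ref{lem:poly} (Polynomial Weights):
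\begin{proof}
On the complex disk of radius $2$ around $5/2$, the function $y^p$ is analytic and has modulus at most $(9/2)^p$. By Cauchy's estimate, its Taylor coefficients $\binom pu(5/2)^{p-u}$ have modulus at most $(9/2)^p2^{-u}$. On $[1,4]$ we have $|y-5/2|\le3/2$, so truncating after degree $J$ costs at most $3(9/2)^p(3/4)^J$. This is at most $\epsilon/8$ for some $J=O(\log\frac1\epsilon)$. Rounding each remaining coefficient to a dyadic rational within $\epsilon/(8(J+1)2^J)$ costs at most another $\epsilon/8$.
\qed
\end{proof}

\noindent Proof of Theorem~\ref{thm:barrier} (Matrix Products):
\begin{proof}
Let $X,Y$ be the matrices, indexed by $[N]$. Take $m=N^2$ and $n=3N^2$. Put the symbol $a$ at position $uN+a$ of the pattern whenever $X_{ua}=1$. Put the symbol $a$ at position $N^2+v(N+1)+a$ of the text whenever $Y_{av}=1$. Fill the rest of the pattern with the symbol $N$, and the rest of the text with the symbol $N+1$.

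The occurrences that represent $X_{ua}$ and $Y_{av}$ are aligned at the shift $s(u,v)=N^2+v(N+1)-uN$, which lies in $[n-m+1]$. This shift determines $v$, as its residue modulo $N$, and then determines $u$. Hence $d(s(u,v))=N^2-(XY)_{uv}$. With $\epsilon=N^{-3/2-\gamma}$, we obtain every entry within $\epsilon N^2=N^{1/2-\gamma}$, in time $\tO(N^{2+\kappa(3/2+\gamma)})$. Since $\kappa<\frac23$, this is $O(N^{3-\gamma})$ for a sufficiently small $\gamma>0$.
\qed
\end{proof}

\end{document}
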